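\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bir}{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ivol}{Ivol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Div}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\title{Boundedness of bases of slc log Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ample models of semi-log canonical good minimal models of fixed dimension, fixed Iitaka volume and rational DCC coefficients form a bounded family, and that a bounded multiple of the log canonical divisor is base point free. Nothing is assumed about the fibres or the number of irreducible components. More generally, each stratum of the base of a log Calabi-Yau fibration is bounded in terms of its own volume.

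The proofs rest on a criterion which says exactly when a set of generalised lc models of fixed volume is bounded together with its canonical polarisation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field $\Bbbk$ is algebraically closed of characteristic zero, and all divisors have rational coefficients.\\

\textbf{Bases of fibrations.}
Let $(X,B)$ be a projective lc pair such that $K_X+B$ is semi-ample, defining a contraction $f\colon X\to Z$. Adjunction makes $Z$ into a generalised pair $(Z,B_Z+M_Z)$. Birkar and Hacon \cite[Theorem 1.3]{BH} proved that these generalised pairs are bounded if one fixes the dimension, a DCC set of coefficients and the Iitaka volume, provided that the general fibres carry a polarisation $A$ of fixed volume, with DCC coefficients, which contains no non-klt centre. They asked whether the polarisation is needed \cite[Question 5.2]{BH}.

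We strengthen their theorem in three ways. The polarisation is removed, $X$ is allowed to be semi-log canonical (slc), and the statement is localised to a single stratum of the base.

When $X$ is slc, the irreducible components $Z_j$ of $Z$ may have different dimensions. Writing $K_X+B\sim_\Q f^*H$, we put
$$
\Ivol(K_X+B):=\sum_j H^{\dim Z_j}\cdot Z_j .
$$
For irreducible $X$ this is the usual Iitaka volume.

\begin{thm}\label{t-slc}
Let $d\in\N$, $\Phi\subset\Q^{\ge0}$ be a DCC set, and $v\in\Q^{>0}$. There is $m\in\N$ with the following property. Suppose that
\begin{itemize}
\item $(X,B)$ is a projective slc pair of dimension $d$,
\item the coefficients of $B$ belong to $\Phi$,
\item $K_X+B$ is semi-ample, with associated contraction $f\colon X\to Z$, and
\item $\Ivol(K_X+B)=v$.
\end{itemize}
Then $m(K_X+B)\sim f^*L$ for a very ample line bundle $L$ on $Z$. In particular the $Z$ form a bounded family. When $X$ is normal, the generalised pairs $(Z,B_Z+M_Z)$ also form a bounded family.
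\end{thm}

The last assertion answers \cite[Question 5.2]{BH}, with the DCC condition imposed on the boundary of the total space. The two extreme cases of the theorem are the boundedness of stable pairs \cite{HMX18}, where $Z=X$, and the index theorem for slc log Calabi-Yau pairs \cite{OAI1}, where $Z$ is a point.

A \emph{stratum} of $Z$ is the image of an irreducible component, or of a non-klt centre, of the normalisation of $(X,B)$. Theorem \ref{t-slc} follows by applying the next result to the components of $Z$.

\begin{thm}\label{t-stratum}
Let $d,\Phi,v$ be as above. There is $m\in\N$ with the following property. Suppose that
\begin{itemize}
\item $(X,B)$ is a projective slc pair of dimension $d$ with coefficients in $\Phi$,
\item $f\colon X\to Z$ is a contraction with $K_X+B\sim_\Q f^*H$, and
\item $W$ is a stratum of $Z$ such that $H|_W$ is ample of volume $v$.
\end{itemize}
Then over a neighbourhood of $W$ we have $m(K_X+B)\sim f^*L$ for a line bundle $L$ such that $L|_W$ is very ample. In particular the $W$ form a bounded family.
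\end{thm}

Here $H$ need not be ample or of bounded volume on $Z$. For instance, taking $f$ to be the identity, the Cartier index of $K_X+B$ along a non-klt centre on which it is ample is bounded in terms of $d$, $\Phi$ and the volume of that centre alone.

\begin{exa}
(1) Theorem \ref{t-slc} cannot be obtained by applying its normal case to the normalisation. Let $C'\to C$ be a cyclic \'etale cover of degree $n$ of a curve of genus two, and let $\Z/n$ rotate a cycle $I_n$ of $n$ rational curves. The surface $X=(I_n\times C')/(\Z/n)$ has base $C$ and Iitaka volume $2$. Its normalisation has base $C'$ and Iitaka volume $2n$.

(2) All components of $Z$ must be counted. Let $(Y,B_Y)$ be the blowup of the cone over an elliptic curve $E$, as in \cite[\S5.2]{BH}. Glue it along the exceptional curve to a fibre of $E\times C\to C$. The base is the union of the cone and $C$. Its two-dimensional volume is fixed, but $C$ can have any positive genus.

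(3) An upper bound on the Iitaka volume does not bound $m$. On a Halphen surface of index $n$ (see \cite[Example 3.1]{BH}), let $B$ be the sum of two general fibres. The Iitaka volume is $2-\frac1n$, so $n$ divides $m$.
\end{exa}

\textbf{Generalised lc models.}
Let $\mathcal F(d,\Phi,p,v)$ be the set of projective generalised lc pairs $(Z,B+M)$ of dimension $d$ such that the coefficients of $B$ are in $\Phi$, $p$ times the nef part is b-Cartier, and $K_Z+B+M$ is ample of volume $v$. This set is not bounded in general \cite[\S5.3]{BH}, even for surfaces \cite{HJ}. Our main tool identifies the obstructions.

\begin{thm}\label{t-criterion}
Let $d,\Phi,v$ be as above, $p\in\N$, and $\mathcal E\subset\mathcal F(d,\Phi,p,v)$. For $(Z,B+M)\in\mathcal E$ write $H=K_Z+B+M$. The following are equivalent.
\begin{enumerate}
\item There is $m\in\N$ such that $mH$ is a very ample Cartier divisor for every member of $\mathcal E$.
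\item There are $q\in\N$ and $\delta>0$ such that, for every member of $\mathcal E$ and each of its generalised non-klt centres $W$, the divisor $qH$ is Cartier at the generic point of $W$ and $\vol(H|_W)\ge\delta$.
\end{enumerate}
When these hold, the volumes $\vol(H|_W)$ and the thresholds $\lct(Z,B+M;\mm_z)$ of closed points $z\in Z$ take only finitely many values.
\end{thm}

The example in \cite[\S5.2]{BH} violates only the first condition in (2), and the one in \cite[\S5.3]{BH} violates only the second. So neither condition can be dropped, and these two examples account for every failure of (1).\\

\textbf{Earlier work.}
Boundedness of bases in the klt case was conjectured by Li \cite{Li}. It follows from the boundedness of generalised klt models \cite[Theorem 1.4]{B21} together with the recent bounds on denominators of moduli divisors due to OpenAI \cite{OAI2} and Hu, Liu and Shen \cite{HLS}. For lc pairs the latter papers give a bounded multiple of $K_X+B$ defining $f$ birationally, and \cite{HLS} proves the DCC for Iitaka volumes. The boundedness of slc stable minimal models \cite[Corollary 1.3]{HLS} requires a polarisation on $X$. The moduli divisor is b-semi-ample \cite{BFMT}, and an effective form of this would reduce the normal case of Theorem \ref{t-slc} to \cite{HMX18}. We do not use b-semi-ampleness.

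From \cite{OAI1,HLS} we use one statement, Theorem \ref{t-index} below. Theorem \ref{t-criterion} is independent of it. Several ideas also come from elsewhere. Obtaining a minimal model of a family from one fibre follows \cite{HMX18}. Section 5 relies on Koll\'ar's sources \cite{K13}, and on Fujino's method of bounding indices by pluricanonical characters \cite{Fuj01}. Inertia characters are used to bound moduli denominators in \cite{OAI2,HLS}; we adapt this to strata, where Stein degrees are unbounded.

\section{Preliminaries}

\subsection{Divisors}
We identify a $\Q$-Cartier divisor with the b-divisor formed by its pullbacks. Thus divisors on birational varieties are compared on a common resolution. The coefficient of $D$ along a prime divisor $E$ is $\mu_ED$. A divisor is \emph{abundant} if its Kodaira dimension is non-negative and equals its numerical dimension $\kappa_\sigma$. For nef divisors we write $\nu$ for $\kappa_\sigma$. By \cite[Theorem A]{FKL},
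\begin{equation}\label{e-fkl}
\text{if $Q\le Q'$ are nef and big and have the same volume, then $Q=Q'$.}
\end{equation}

\subsection{Generalised pairs}
We follow the conventions of \cite[\S2]{BH}. We abbreviate generalised lc, klt and dlt to glc, gklt and gdlt, and we call generalised non-klt centres simply \emph{centres}. We need the following facts. The pairs are projective, except possibly in (G4) and (G6).
\begin{itemize}
\item[(G1)] Fix the dimension, a DCC set of coefficients and a b-Cartier index for the nef part. Then the volumes of $K_Z+B+M$ for glc pairs satisfy the DCC \cite[Theorem 1.3]{B21}.
\item[(G2)] Consider a $\Q$-factorial gdlt pair with $K_Z+B+M$ pseudo-effective. An MMP with scaling of an ample divisor either terminates or has scaling numbers tending to $0$ \cite[Lemma 4.4]{BZ}. It terminates if the pair has a weak lc model \cite[Theorem 4.1]{HL}. (An MMP over the weak lc model, starting from a common resolution, gives the minimal model required there.)
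\item[(G3)] A gklt pair with abundant $K_Z+B+M$ has a good minimal model. This is \cite[Lemma 3.10]{Has} applied to the Iitaka fibration; see also \cite[\S5]{LX}.
\item[(G4)] Among the centres of a glc pair through a given point, at most one is minimal \cite[Theorem 1.4]{FS}.
\item[(G5)] Let $W$ be a centre of a glc pair, and let $L$ be Cartier with $L-(K_Z+B+M)$ ample. Then $H^0(Z,L)\to H^0(W,L)$ is onto and $H^j(W,L)=0$ for $j>0$ \cite[Theorem 1.1]{CLX}.
\item[(G6)] On the gklt locus, a $\Q$-Cartier divisor which is Cartier on some resolution is Cartier. Indeed, the variety is locally of klt type. Run an MMP from the resolution to a small $\Q$-factorialisation, and apply the base point free theorem to each contraction, including the final small one.
\end{itemize}

\subsection{Adjunction for fibrations}\label{ss-adj}
Let $(S,B_S+M_S)$ be a projective glc pair, and let $g\colon S\to V$ be a contraction with $K_S+B_S+M_S\sim_\Q g^*H_V$. The valuation of a prime divisor $E$ over $S$ restricts on $\Bbbk(V)$ either trivially, or to $m_E$ times the valuation of a prime divisor $F$ over $V$. In the second case we write $E\mapsto F$. Put
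\begin{equation}\label{e-disc}
a(F)=\min_{E\mapsto F}\frac{a(E,S,B_S+M_S)}{m_E}.
\end{equation}
By \cite[Theorem 1.4]{Fil}, these are the log discrepancies of a glc pair with $K_V+B_V+M_V=H_V$. Its centres are the images of those centres on $S$ which do not dominate $V$.

\subsection{Families}\label{ss-fam}
In Sections 3 and 4 we use the following setting.
\begin{itemize}
\item $\mathcal X\to T$ is a contraction onto a smooth variety.
\item We are given a boundary on $\mathcal X$ which is log smooth over $T$, and a $\Q$-divisor $\mathcal M$.
\item $t_i\in T$ are closed points such that every infinite subsequence is dense.
\item $\mathcal M$ is nef on the fibre over each $t_i$.
\end{itemize}
The geometric generic fibre is denoted $(X,\Delta+M)$, and $D=K_X+\Delta+M$. Note that $M$ is nef. Finitely many objects on $X$ can be spread out after replacing $T$ by an open subset of a finite cover and discarding finitely many $t_i$. We do this without comment, and we denote specialisation at $t_i$ by a subscript $i$. For any fixed line bundle, we may thus assume that all its sections on $X_i$ are specialisations of sections on $X$.

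\begin{lem}\label{l-inv}
We have $\vol(D_i)=\vol(D)$. If $M_i$ is ample, then for sufficiently divisible $m$, all sections of $mD_i$ extend over a neighbourhood of $t_i$.
\end{lem}
\begin{proof}
If $M_i$ is ample, then near $t_i$ the divisor $\Delta+M$ is $\Q$-linearly equivalent to a big klt boundary which is log smooth over $T$. Both claims then follow from \cite[Theorem 1.8]{HMX13}. In general, add a small ample divisor to $\mathcal M$ and let it tend to zero.
\end{proof}

\subsection{Slc fibrations}\label{ss-slc}
An \emph{slc log Calabi-Yau fibration} $f\colon(X,B)\to Z$ consists of a quasi-projective slc pair and a projective morphism onto a quasi-projective scheme, such that $f_*\OO_X=\OO_Z$ and $K_X+B\sim_\Q f^*H$ for a $\Q$-line bundle $H$. The \emph{strata} of a dlt pair are the variety itself and its non-klt centres.

By \cite[Theorem 1.2]{Fuj14}, $[Z,H]$ is a quasi-log canonical pair whose qlc strata are the strata of $Z$ defined in the introduction. So every stratum $W$ is quasi-log canonical, and it is normal at the points lying on no smaller stratum \cite[Theorems 6.3.5 and 6.3.11]{Fuj17}. Moreover \cite[Theorem 1.1]{Fuj16} gives:
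\begin{itemize}
\item[(Q)] Suppose $Z$ is projective and $W$ is a stratum or all of $Z$. If $L$ is an ample line bundle on $W$ with $L-H|_W$ ample, then a multiple of $L$ depending only on $\dim W$ is very ample.
\end{itemize}

The next theorem is due to OpenAI \cite[Theorems 1.1 and 6.1]{OAI1}. In this form it follows from \cite[Corollary 1.5]{HLS}. Like the other quoted results, it passes from $\mathbb C$ to any algebraically closed field of characteristic zero.

\begin{thm}\label{t-index}
Let $d\in\N$ and let $\Phi\subset\Q^{\ge 0}$ be a DCC set. There is an even $p_0\in\N$ such that the following holds for every projective klt pair $(S,B_S)$ of dimension $\le d$ with coefficients in $\Phi$ and $K_S+B_S\sim_\Q0$. We have $p_0(K_S+B_S)\sim0$, and every crepant birational self-map of $(S,B_S)$ acts trivially on $H^0(p_0(K_S+B_S))$.
\end{thm}

\section{Minimal models in families}

We work in the setting of \ref{ss-fam}. The first lemma passes from a closed fibre to the generic fibre, and the second goes back.

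\begin{lem}\label{l-generic}
Assume that $D_1$ is big and that $(X_1,\Delta_1+M_1)$ has a weak lc model. Let $G$ be a divisor such that $G$ and $D+G$ are ample over $T$. Then every MMP on $D$ with scaling of $G$ terminates.
\end{lem}
\begin{proof}
For rational $s>0$, the divisor $D+sG$ is big and $\Q$-linearly equivalent to the log canonical divisor of a klt pair. So it has a good minimal model. Let $P(s)$ be the semi-ample divisor on this model. By the negativity lemma, it is the largest nef divisor $\le D+sG$. Define $P^1(s)$ on $X_1$ in the same way. By (G2), the MMP with scaling on $X_1$ terminates, so $P^1(s)$ is an affine function of $s$ on some interval $(0,s_0]$.

Take rational $s,s'\in(0,s_0]$ and $\lambda\in(0,1)$. Put $s''=\lambda s+(1-\lambda)s'$ and $Q=\lambda P(s)+(1-\lambda)P(s')$. Then $Q\le P(s'')$. For divisible $m$, consider the linear system spanned by products of sections of $m\lambda(D+sG)$ and of $m(1-\lambda)(D+s'G)$. Its movable part is $mQ$. By Lemma \ref{l-inv} it specialises onto the corresponding system on $X_1$, whose movable part is $mP^1(s'')$. Let $d=\dim X$. The intersection points of $d$ general members on $X_1$ outside the base locus are isolated, so they persist in nearby fibres. Hence
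$$
Q^d\ge P^1(s'')^d=\vol(D_1+s''G_1)=\vol(D+s''G)=P(s'')^d .
$$
By \eqref{e-fkl}, $Q=P(s'')$. So $P(s)$ is affine on $(0,s_0]$.

If the MMP is infinite, then by (G2) its scaling numbers satisfy $s_0\ge\lambda_{j-1}>\lambda_j>0$ for some $j$. On the $j$-th model, the pushforward of $D+sG$ equals $P(s)$ for $s\in[\lambda_j,\lambda_{j-1}]$. It therefore equals $P(s)$, and so is nef, for all $s\in(0,s_0]$. This contradicts $\lambda_j>0$.
\end{proof}

We call a divisor on a projective variety over $\overline{\Bbbk(T)}$ \emph{generically nef} if, after spreading out and shrinking $T$, it is nef on all fibres. This property is preserved by pullback, and it descends along surjective morphisms.

\begin{lem}\label{l-spread}
Let $(Y,B_Y+M_Y)$ be a projective glc pair over $\overline{\Bbbk(T)}$. Assume that $P=K_Y+B_Y+M_Y$ is nef, and that it is abundant on $Y$ and on the normalisation of every centre. Then $P$ is generically nef.
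\end{lem}
\begin{proof}
We may assume the pair is $\Q$-factorial gdlt. Put $S=\lfloor B_Y\rfloor$. By adjunction and induction on dimension, $P$ is generically nef on each component of $S$. By \cite[Proposition 2.1]{Kaw}, there are a resolution $\pi\colon Y'\to Y$ and a contraction $g\colon Y'\to V$ with $\pi^*P\sim_\Q g^*P_V$, where $P_V$ is nef and big. If some component of $\pi^*S$ dominates $V$, then $P_V$ is generically nef, and hence so is $P$.

Otherwise $\frac12P-\epsilon S$ is $\Q$-linearly equivalent to an effective divisor for small $\epsilon>0$, so $P-\epsilon S$ is abundant. The pair $(Y,B_Y-\epsilon S+M_Y)$ is gklt. By (G2) and (G3), an MMP with scaling ends with a model $Y^+$ on which $P^+-\epsilon S^+$ is semi-ample. Write
$$
P-\epsilon S=(1-\epsilon)P+\epsilon(K_Y+B_Y-S+M_Y).
$$
If $\epsilon$ is small in terms of the Cartier index of $P$, the bound on lengths of extremal rays shows that each step is $P$-trivial and preserves this index \cite[Lemma 4.4]{BZ}. Thus $P^+=P$ as b-divisors. In particular $P^+$ is generically nef on each component of $S^+$.

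Semi-ampleness spreads out. So after shrinking $T$, a curve $C$ in a fibre with $P^+\cdot C<0$ has $S^+\cdot C<0$. Then $C$ lies in $S^+$, which is impossible.
\end{proof}

\section{Boundedness of generalised lc models}

\begin{proof}[Proof of Theorem \ref{t-criterion}]
Clearly (1) implies (2), with $q=m$ and $\delta=m^{-d}$. Assume (2). It is enough to show that every sequence $(Z_i,B_i+M_i)$ in $\mathcal E$ has a subsequence which satisfies (1) and the final assertion. We pass to subsequences freely.\\

\emph{Step 1. We construct a family.}
By \cite[Theorem 1.5]{B21}, the coefficients of the $B_i$ lie in a finite set. By \cite[Theorem 1.2 and Proposition 5.2]{B21} we obtain a family as in \ref{ss-fam} with the following properties; see the proofs of \cite[Lemma 6.4(ii), and Lemma 6.5, Step 3]{BH}.
\begin{itemize}
\item There are birational contractions $X_i\bir Z_i$, and $\Delta_i$ is the birational transform of $B_i$ plus the reduced exceptional divisor.
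\item The nef part descends to $X_i$. After replacing $p$ by a fixed multiple, it agrees with $\mathcal M|_{X_i}$ up to $\frac1p$ times a principal divisor.
\item $D_i\ge H_i$ and $\vol(D_i)=v$.
\end{itemize}
We may assume that $p$ divides $q$, and so identify the nef part with $\mathcal M|_{X_i}$. Note that $Z_i$ is a weak lc model of $(X_i,\Delta_i+M_i)$.

By Lemma \ref{l-generic}, $(X,\Delta+M)$ has a gdlt minimal model $Y$. Let $P$ be the pushforward of $D$ to $Y$. Then $P^d=v$ by Lemma \ref{l-inv}. Replace $X$ by a higher log resolution, adding the reduced exceptional divisor to $\Delta$. We can then assume that $X\to Y$ is a morphism, and that every centre on $Y$ is the image of a prime divisor $S\subset X$ with log discrepancy zero on $Y$. Call these finitely many divisors \emph{marked}. They are components of $\lfloor\Delta\rfloor$, and $\mu_S(D-P)=0$. The listed properties are unaffected.

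The divisor $D_i-P_i$ is effective and exceptional over $Y_i$. So the negativity lemma gives
$$
N_i:=P_i-H_i\ge0 .
$$
Our first goal is $N_i=0$.\\

\emph{Step 2. We bound the numerical dimension of $P$ on a marked divisor $S$.}
Choose $G$ very ample over $T$ such that $G\pm D$ are ample over $T$. Run the MMP with scaling of $G$ on $X$ and on each $X_i$. By Lemma \ref{l-generic} and (G2), these end with models $Y'$ and $Y_i^\sharp$, on which the pushforwards of $D$ and $D_i$ equal $P$ and $H_i$ as b-divisors. We mark pushforwards to these models by $'$ and $\sharp$. The divisor $S$ is not contracted on $Y'$, since $\mu_S(D-P)=0$.

For rational $s>0$ and $\epsilon\in[0,1]$, Lemma \ref{l-inv} gives
$$
\vol(D+sG-\epsilon S)=\vol(D_i+sG_i-\epsilon S_i).
$$
For $\epsilon\ll s\ll1$, these volumes can be computed on $Y'$ and $Y_i^\sharp$. The derivative of the volume at a nef and big class $\xi$ in a direction $\gamma$ is $d\,\xi^{d-1}\cdot\gamma$ \cite{BFJ}. Differentiating at $\epsilon=0$, we get
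$$
(P+sG')^{d-1}\cdot S'=(H_i+sG_i^\sharp)^{d-1}\cdot S_i^\sharp\qquad\text{for }0<s\ll1 .
$$
Since $P+sG'$ is nef and $G'|_{S'}$ is big, the left side is at least a positive multiple of $s^{d-1-\nu(P|_S)}$. So $S_i^\sharp\ne0$, and its image $W_i$ in $Z_i$ is a centre. We may assume that $k=\dim W_i$ is independent of $i$. The right side is $O(s^{d-1-k})$. Therefore $\nu(P|_S)\le k$.\\

\emph{Step 3. We give a sufficient condition for a function to be a section of $mP_i$ on $S_i'$.}
Fix a multiple $r$ of $q$ such that $rP$ is Cartier on $Y'$ and on $Y$. Now fix $i$. By (2), after adding $\frac1q$ times a principal divisor to the nef part, we may assume that $W_i\not\subset\Supp H_i$. This changes $H_i,P_i,D_i$ by the same divisor, and it preserves the linear equivalence classes of their multiples by $r$.

Let $S_i^\sharp\to V\to W_i$ be the Stein factorisation, and let $H_V$ be the pullback of $H_i$. Divisorial adjunction gives a gdlt pair on $S_i^\sharp$. Then \ref{ss-adj} gives a glc pair with $K_V+B_V+M_V=H_V$. Denote their log discrepancies by $a(E)$ and $a(F)$. Suppose that $r$ divides $m$ and that $\varphi\in\Bbbk(V)^*$ satisfies
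\begin{equation}\label{e-sec}
\mu_F(\Div\varphi+mH_V)+a(F)>0\quad\text{for all prime divisors $F$ over $V$.}
\end{equation}
We claim that $\varphi$ is a section of $mP_i$ on $S_i'$.

The divisor $S_i$ is not a component of $D_i-H_i\ge N_i$. So $N_i$ restricts to an effective b-divisor $N$ on it, and $P_i|_{S_i}=H_V+N$. Let $E$ be a prime divisor on the normal variety $S_i'$. Adjunction from $Y_i'$ gives an effective boundary on $S'_i$. Comparing the two adjunctions on a common resolution, we find $a(E)\le1+\mu_EN$. If $E\mapsto F$, then \eqref{e-disc} and \eqref{e-sec} give
$$
\mu_E(\Div\varphi+mP_i|_{S_i})>-a(E)+m\,\mu_EN\ge-1 .
$$
The left side is an integer, so it is non-negative. If $E$ dominates $V$, the left side equals $m\,\mu_EN\ge0$. This proves the claim.\\

\emph{Step 4. We show that $\kappa(P|_S)\ge k$.}
It suffices to find $m$, independent of $i$, such that the sections of $mP_i$ on $S_i'$ define a map with image of dimension $\ge k$. If $k=0$, take $m=r$ and $\varphi=1$. Assume $k>0$.

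On a common resolution $\tilde S$ of $S_i$ and $S_i^\sharp$, the divisors $G_i$ and $H_i$ are nef, and $G_i-H_i$ is pseudo-effective. So for every $j$,
$$
H_i^j\cdot G_i^{d-1-j}\cdot\tilde S\le G^{d-1}\cdot S=:C .
$$
Let $U\subset\tilde S$ be the intersection of $d-1-k$ general members of $|G_i|$. Then $U\to V$ is surjective and generically finite, say of degree $\ell$, and
\begin{equation}\label{e-deg}
\ell\cdot\deg(V/W_i)\cdot\vol(H_i|_{W_i})\le C .
\end{equation}
Choose a resolution $V'\to V$ such that the nef part descends to it, $\Supp M_{V'}\cup\Supp H_V$ has simple normal crossings on it, and the normalisation $U'$ of $V'$ in $\Bbbk(U)$ maps to $U$. Let $L$ be the norm of $G_i|_{U'}$ under $U'\to V'$. It is big and base point free, and $H_V^{k-1}\cdot L\le C$. On the other hand, $H_V^k\ge\delta$ by (2).

Fix a multiple $m$ of $r$ with $(m-1)\delta>k(k+1)C$, and put $Q=M_{V'}+(m-1)H_V$. By Siu's inequality \cite[Theorem 2.2.15]{Laz}, $R=\lceil Q\rceil-(k+1)L$ is big. By Nadel vanishing \cite[Theorem 11.2.12]{Laz}, the function
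$$
j\mapsto h^0\big(\OO(K_{V'}+R+jL)\otimes\mathcal J(\|R\|)\big),\qquad j\ge0,
$$
is a polynomial of degree $k$. It is non-zero at some $j\le k$, so $|K_{V'}+R+kL|\neq\emptyset$. Hence $|K_{V'}+\lceil Q\rceil|$ contains $|L|$ plus a fixed divisor, and defines a generically finite map.

Let $\varphi$ be a non-zero section of $K_{V'}+\lceil Q\rceil$. The pair $(V',\lceil Q\rceil-Q)$ is klt. So on every higher model $V''$, all coefficients of $\Div\varphi+K_{V''}+Q$ are $>-1$. Since $K_{V''}+Q=mH_V-B_{V''}$, this is \eqref{e-sec}. Step 3 now gives the required sections.\\

\emph{Step 5. We show that $N_i=0$.}
By Steps 2 and 4, $P$ is abundant on every marked divisor, and hence on every centre of $Y$. It is big on $Y$. By Lemma \ref{l-spread} we may assume that all $P_i$ are nef. Since $P_i^d=v=H_i^d$, \eqref{e-fkl} gives $P_i=H_i$.

Thus there are morphisms $X_i\to Y_i\to Z_i$, the second one crepant. Moreover $rH_i$ is Cartier on $X_i$, and every centre on $Z_i$ is the image $W_i$ of a marked divisor.\\

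\emph{Step 6. We bound the Cartier index of $H_i$ at a closed point $z\in Z_i$.}
If $z$ lies on no centre, then $rH_i$ is Cartier at $z$ by (G6). If $z$ is a centre, then $qH_i$ is Cartier at $z$ by (2). Otherwise let $W_i$ be the minimal centre through $z$, and use the notation and normalisation of Steps 3 and 4. By \eqref{e-deg}, both $\ell$ and $\deg(V/W_i)$ are at most $C/\delta$.

The divisor $rH_V$ is Cartier on $U'$. Taking norms, $\ell rH_V$ is Cartier on $V'$. By minimality of $W_i$, the pair on $V$ is gklt over $z$. So by (G6), $\ell rH_V$ is Cartier at a point $x\in V$ over $z$.

Let $n$ be the Cartier index of $\ell rH_i$ at $z$, and write $n\ell rH_i=\Div h$ near $z$. Then $h$ is a unit at the generic point of $W_i$. Near $x$, its restriction to $V$ is a unit times an $n$-th power. Replace $Z_i$ by an \'etale neighbourhood of $z$, and $V$ by the component of its pullback through $x$. We may then assume that $h|_V$ is an $n$-th power.

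Let $\hat Z\to Z_i$ be the index one cover given by $\sqrt[n]{h}$. It is \'etale in codimension one and over the generic points of $W_i$. It has a single point $\hat z$ over $z$, and it carries a crepant glc structure. The components of the preimage of $W_i$ through $\hat z$ are minimal centres through $\hat z$. By (G4) there is only one, say $\hat W$. So $\hat W$ is invariant under the covering group, and it has degree $n$ over its image. Since $h|_V$ is an $n$-th power, $V\to W_i$ factors through $\hat W$. Therefore $n\le C/\delta$.\\

\emph{Step 7. We show that $P$ is semi-ample, and conclude.}
We use the base point free method. Choose $m$ such that $mP$ and all $mH_i$ are Cartier, and such that the base locus of $|mP|$ on $X$ is the stable base locus. Suppose that it is not empty. On a log resolution of the system, write $|mP|=|A|+F$ with $|A|$ free. Let $c\ge0$ be the generalised lc threshold of $F$ with respect to the pair on $Y$. Let $E$ be a component of $F$ computing it.

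Spread these out. Adding $cF_i$ to the boundary and $cA_i$ to the nef part gives a glc pair on $Z_i$, whose log canonical divisor is $\Q$-linearly equivalent to $(1+cm)H_i$. The image $W_i'$ of $E_i$ is one of its centres. By (G5), for $j>c+1$ the sections of $jmH_i$ on $W_i'$ extend to $Z_i$, and their dimension is a non-zero polynomial in $j$ of degree $<d$. So for some $j\le c+d+2$, which we may take independent of $i$, there is a section of $jmP_i$ not vanishing on $E_i$. For large $i$ it is the specialisation of a section of $jmP$. But all sections of $jmP$ vanish on $E$, a contradiction.

Thus $P$ is semi-ample. Its contraction spreads out to $\mathcal X\to\mathcal Z\to T$, where $\mathcal Z\to T$ has normal fibres and a multiple of $P$ descends to a relatively very ample divisor. The fibre over $t_i$ is $Z_i$. This proves (1).

The volumes $\vol(H_i|_{W_i})$ now have bounded denominators, and they are at most $C$ by \eqref{e-deg}. Finally, the threshold of $\mm_z$ is computed on $X_i$ by the specialisation of one crepant sub-boundary on $X$. Resolving the ideal of the graph of $\mathcal X\to\mathcal Z$, and using Noetherian induction on $\mathcal Z$, we see that it takes finitely many values.
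\end{proof}

\section{Boundedness of bases of fibrations}

We now verify the criterion on every stratum. Throughout, $f\colon(X,B)\to Z$ is an slc log Calabi-Yau fibration with $\dim X\le d$ and with coefficients in $\Phi$. We enlarge $\Phi$ so that it contains $1$ and is closed under taking differents. It remains a DCC set \cite[\S4]{HMX14}. Let $p_0$ be given by Theorem \ref{t-index}.

A \emph{dlt model} will mean a dlt pair $(Y,B_Y)$, projective over $Z$, which is crepant birational over $Z$ to a component of the normalisation of $(X,B)$.

\subsection{Residues}
Let $q$ be even, and let $\omega$ be a local section of $q(K_X+B)$. It has a Poincar\'e residue $\Res_S\omega$ on each stratum $S$ of a dlt model. We write $(S,\theta)\simeq(S',\theta')$ if some birational map $S\bir S'$ pulls $\theta'$ back to $\theta$.

\begin{lem}\label{l-res}
Assume that the closed point $z\in Z$ is a stratum, and that $\omega$ generates $q(K_X+B)$ over a neighbourhood of $z$. Let $S$ be minimal among the strata of a dlt model $Y$ which meet the fibre over $z$.
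\begin{enumerate}
\item $S$ maps to $z$, and up to $\simeq$, the pair $(S,\Res_S\omega)$ is independent of $Y$ and $S$.
\item Suppose that $p_0$ divides $q$. Let $\gamma$ be a birational self-map of $X$ lying over an automorphism of $(Z,z)$. If $\gamma^*\omega=\lambda\omega$ with $\lambda\in\Bbbk^*$, then $\lambda=1$.
\end{enumerate}
\end{lem}
\begin{proof}
For normal $X$, (1) is the uniqueness and birational invariance of sources and their residue maps \cite[Theorems 4.40 and 4.45]{K13}. The identifications there are composed of $\mathbb P^1$-links and of maps between minimal strata of crepant log smooth models (cf. \cite[Lemma 4.9]{Fuj00}). Both kinds preserve residues of even weight.

In general, $X$ is the quotient of its normalisation $X^\nu$ by the relation generated by an involution $\tau$ of the normalised conductor $\Gamma$. The residue $\Res_\Gamma\omega$ is $\tau$-invariant \cite[Propositions 5.3 and 5.8]{K13}. The Stein factorisations of $X^\nu\to Z$ and $\Gamma\to Z$ give disjoint unions of log Calabi-Yau fibrations with normal total spaces. Denote their bases by $Z^\sharp$ and $Z_\Gamma$.

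Let $y\in Z_\Gamma$ lie over $z$. By \cite[Corollary 4.42 and Theorem 4.45]{K13}, $y$ is a stratum if and only if its image in $Z^\sharp$ is one, and then the two residue classes agree. The same holds for $y$ and $\tau(y)$. As $f^{-1}(z)$ is connected, these relations connect all the points of $Z^\sharp$ over $z$. One of these points is a stratum. So all of them are, and they have the same residue class. This proves (1).

In (2), the map $\gamma$ is crepant over a neighbourhood of $z$, because $\omega$ determines the boundary there. So it carries $(Y,S)$ to another admissible choice. By (1), $(S,\Res_S\omega)\simeq(S,\lambda\Res_S\omega)$. As $(S,B_S)$ is a projective klt log Calabi-Yau pair with coefficients in $\Phi$, Theorem \ref{t-index} gives $\lambda=1$.
\end{proof}

Let $W$ be a stratum of dimension $k$, and let $A_1,\dots,A_k$ be general very ample divisors on $Z$. Then $(X,B+\sum f^*A_j)$ is slc, and the points of $W\cap\bigcap A_j$ are strata for this pair. The new strata of a dlt model are the components of intersections of old strata with some of the $f^*A_j$. So Lemma \ref{l-res}(1) implies:
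\begin{equation}\label{e-contain}
\begin{minipage}{0.85\textwidth}
a stratum of a dlt model whose image contains $W$ contains a stratum whose image is $W$.
\end{minipage}
\end{equation}

\subsection{The index at the generic point of a stratum}

\begin{prop}\label{p-local}
There is a multiple $p$ of $p_0$, depending only on $d$ and $\Phi$, such that $p(K_X+B)\sim0$ over a neighbourhood of the generic point of every stratum of $Z$.
\end{prop}
\begin{proof}
Adding the $f^*A_j$ to $B$, we may assume that the stratum is a closed point $z$. We shrink $Z$ around $z$ freely.\\

\emph{Step 1. Suppose that $p_0$ divides $p$ and that $pB$ is integral.}
Choose $n$ and a generator of $np(K_X+B)$. Taking an $n$-th root of it gives a cyclic cover $X'\to X$ of degree $n$, possibly disconnected, which is \'etale in codimension one. The pullback $(X',B')$ is slc with coefficients in $\Phi$. The divisor $p(K_{X'}+B')$ has a generator on which the covering group acts by a faithful character.

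Let $X'\to Z'\to Z$ be the Stein factorisation. The points of $Z'$ over $z$ form one orbit, and they are strata. By Lemma \ref{l-res}(2), their stabilisers are trivial. So $Z'\to Z$ is an \'etale cyclic cover of degree $n$, and $X'=X\times_ZZ'$. Comparing eigensheaves, $\OO_X(p(K_X+B))$ is the pullback of a line bundle. Hence it is trivial over a neighbourhood of $z$.\\

\emph{Step 2. We find a bounded $p$ such that $pB$ is integral near the fibre.}
By Lemma \ref{l-res}(1), we may replace $X$ by a $\Q$-factorial dlt model, $Z$ by the base of its Stein factorisation, and $z$ by any point over it. If $Z$ is a point, we apply global ACC \cite[Theorem 1.5]{HMX14}.

Otherwise we can choose the model so that the sum $E$ of the components of $\lfloor B\rfloor$ mapping to $z$ is non-zero. By \cite[Theorem 1.1]{B12}, an MMP on $K_X+B-E$ over $Z$ ends with a crepant model $(X^+,B^+)$ on which $-E^+$ is nef over $Z$. Each step is $E$-positive, so $E^+\ne0$. Hence $\Supp E^+$ is the whole fibre.

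Thus every other component of $B^+$ which meets the fibre meets a component of $E^+$ in a divisor, and contributes to the different there. The normalised components of $E^+$, with their differents, are projective lc log Calabi-Yau pairs. By global ACC and \cite[Lemma 5.2]{HMX14}, the coefficients of $B^+$ near the fibre lie in a fixed finite set. Let $p$ be a multiple of $p_0$ which clears their denominators. By Step 1, $p(K_{X^+}+B^+)\sim0$ near the fibre. By crepancy, $pB$ is integral there.
\end{proof}

\subsection{Adjunction to strata}

\begin{prop}\label{p-adj}
Let $p$ be as in Proposition \ref{p-local}. There is a DCC set $\Psi\subset\Q^{\ge0}$, depending only on $d$ and $\Phi$, with the following property. Assume that $Z$ is projective, and let $W$ be a stratum of positive dimension, with normalisation $W^\nu$. Then there is a glc pair $(W^\nu,B_W+M_W)$ with
$$
H_W:=K_{W^\nu}+B_W+M_W\sim_\Q H|_{W^\nu}
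$$
such that:
\begin{enumerate}
\item the coefficients of $B_W$ are in $\Psi$, and $p$ times the nef part is b-Cartier;
\item the images of its centres are exactly the strata properly contained in $W$;
\item $pH_W$ is Cartier at the generic point of each centre;
\item if the closed point $z\in W$ lies on no smaller stratum, then
$$
\lct(X,B;\mm_z)=\lct(W^\nu,B_W+M_W;\mm_z).
$$
\end{enumerate}
If $X$ is normal and $W=Z$, this is the usual generalised pair on the base.
\end{prop}
\begin{proof}
\emph{Step 1. We set up adjunction on a finite cover of $W^\nu$.}
Let $\omega$ generate $p(K_X+B)$ over a neighbourhood of the generic point $\eta_W$. For divisible $n$, the form $\omega^n$ is a local generator of the line bundle $f_*\OO_X(np(K_X+B))$. Put $H_W=\frac1{np}\Div(\omega^n|_{W^\nu})$.

Let $S$ be a stratum of a dlt model, minimal among those mapping onto $W$. Let $S\to V\to W^\nu$ be the Stein factorisation, and let $H_V$ be the pullback of $H_W$. The generic fibre $S_\eta$ of $(S,B_S)\to V$ is klt, and $\Div(\Res_S\omega)+pB_S$ is the pullback of $pH_V$.

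Let $k=\dim W$. Choose functions $x_1,\dots,x_k$ on $Z$, regular at $\eta_W$, which give a transcendence basis of $K=\Bbbk(W)$. We use $\alpha=dx_1\wedge\dots\wedge dx_k$ to define the canonical divisors of $W$ and of all its covers. Then $\theta=\Res_S\omega/\alpha^p$ generates $p(K_{S_\eta}+B_{S_\eta})$. Write $H_V=K_V+B_V+M_V$ as in \ref{ss-adj}. For a prime divisor $F$ over $V$, let $\alpha_F$ be a rational $k$-form with a simple pole along $F$. Formula \eqref{e-disc} becomes
\begin{equation}\label{e-moduli}
\mu_FM_V=\min_{E\mapsto F}\frac{1+\frac1p\,\mu_E\Div(\theta\,\alpha_F^p)}{m_E}.
\end{equation}
So the b-divisor $M_V$ depends only on the birational class of $(S_\eta,\theta)$ over $\Bbbk(V)$. It also commutes with finite base change \cite[Proposition 3.1]{Amb}.\\

\emph{Step 2. We descend to $W^\nu$.}
Let $\Omega$ be an algebraic closure of $K$, and let $w\in W_\Omega$ be the closed point given by $K\subset\Omega$. The divisors $A_j=\{x_j=x_j(w)\}$ are generic fibres of the $x_j$. So $(X_\Omega,B+\sum f^*A_j)$ is slc over a neighbourhood of $w$, and $w$ is a stratum.

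Each $K$-embedding $\sigma\colon\Bbbk(V)\to\Omega$ gives a base change $(S_\sigma,\theta_\sigma)$ of $(S_\eta,\theta)$. Here $S_\sigma$ is a minimal stratum over $w$, and $\theta_\sigma$ is the residue of $\omega/\prod(x_j-x_j(w))^p$. By Lemma \ref{l-res}(1), all the $(S_\sigma,\theta_\sigma)$ are birational. This already holds over a finite Galois extension $K'$ of $K$ containing $\Bbbk(V)$. Consequently, every element of $\mathrm{Gal}(K'/K)$ lifts to a birational self-map of $S':=S_\eta\otimes_{\Bbbk(V)}K'$ which preserves $\theta$.

By \eqref{e-moduli}, the moduli b-divisor $M'$ of $(S',\theta)$ is Galois invariant. So $M'$ and $M_V$ are pullbacks of a b-divisor $M_W$ on $W^\nu$. It descends to a nef divisor on any resolution whose normalisation in $K'$ dominates a model to which $M'$ descends.

Put $B_W=H_W-K_{W^\nu}-M_W$. Let $F_V$ be a prime divisor over $V$, lying over a prime divisor $F$ over $W^\nu$ with ramification index $e$. By the Hurwitz formula,
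\begin{equation}\label{e-hurwitz}
a(F_V)=e\cdot a(F,W^\nu,B_W+M_W).
\end{equation}
For divisors on $V$, the numbers $a(F_V)$ are lc thresholds, and they lie in a fixed ACC subset of $[0,1]$ by \cite[Theorem 1.1]{HMX14}. So $(W^\nu,B_W+M_W)$ is a glc pair whose coefficients lie in a fixed DCC set $\Psi$.

Suppose that $X$ is normal and $W=Z$. Then the lc threshold defining the discriminant along a divisor can be computed on $S$, by adjunction and \eqref{e-contain}. For exceptional divisors one first passes to a relative minimal model, as in Step 3. So we recover the usual generalised pair.\\

\emph{Step 3. We show that $p\,\mu_FM_W\in\Z$ for every prime divisor $F$ over $W^\nu$.}
Let $F'$ be a divisor of $K'$ over $F$. Its inertia group is cyclic, say of order $e$ with generator $\gamma$. Choose a local parameter $t$ at $F'$ with $\gamma^*t=\zeta t$, where $\zeta$ is a primitive $e$-th root of unity. Put $\mu=\mu_{F'}M'=e\,\mu_FM_W$.

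Choose $k-1$ elements of $K$ which give a transcendence basis of the residue field of $F$. Pass to the geometric generic fibre of the map they define. We obtain a smooth curve germ $(C,c)$ with parameter $t$, on which $\gamma$ acts fixing $c$. The number $\mu$ is unchanged.

There is a dlt log Calabi-Yau fibration $(\Sigma,\Theta)\to C$ whose generic fibre is crepant to $S'$, such that $\Theta$ contains the reduced fibre over $c$ and has coefficients in $\Phi$. To construct it, take a log resolution of a compactification over $C$. Take as boundary the sum of the horizontal boundary, the horizontal exceptional divisors and the reduced fibre, and run an MMP over $C$. This ends with $K_\Sigma+\Theta\sim_\Q0$ near $c$ by \cite[Theorem 1.8]{B12}, as in Step 2 of the proof of \cite[Theorem 1.3]{BH}.

By \eqref{e-moduli}, over a neighbourhood of $c$ we have
$$
\Div\big(\theta\,(dt/t)^p\big)+p\Theta=p\mu\Div(t).
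$$
By Proposition \ref{p-local}, $p(K_\Sigma+\Theta)$ has a generator near the fibre. Its ratio with $\theta\,(dt/t)^p$ is a function on $C$. Hence $p\mu\in\Z$, and $t^{-p\mu}\theta\,(dt/t)^p$ is a generator. The lift of $\gamma$ multiplies this generator by $\zeta^{-p\mu}$. By Lemma \ref{l-res}(2), $e$ divides $p\mu$. This completes the proof of (1).\\

\emph{Step 4. We prove the remaining assertions.}
By \ref{ss-adj} and \eqref{e-hurwitz}, the centres on $W^\nu$ are the images of the strata properly contained in $S$. So (2) follows from \eqref{e-contain}.

Let $W'\subset W$ be a stratum. By Proposition \ref{p-local}, there is a generator $\omega_1$ of $p(K_X+B)$ over a neighbourhood of $\eta_{W'}$. Then $\omega=h\omega_1$ for a function $h$ on $Z$ which is a unit at $\eta_W$. Over that neighbourhood, $pH_W=\Div(h|_{W^\nu})$. This gives (3).

For (4), recall from \ref{ss-slc} that $W$ is normal at $z$. Let $c=\lct(X,B;\mm_z)$, which is positive and finite. Put
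\begin{equation}\label{e-G}
G=\frac cN\sum_{j=1}^N\Div g_j,\qquad N=\lfloor c\rfloor+1,
\end{equation}
with general $g_j\in\mm_z$. Over a neighbourhood of $z$, the pair $(X,B+f^*G)$ is slc and has $z$ as a stratum. Apply Lemma \ref{l-res}(1) on a dlt model of this pair which is isomorphic to the old one at the generic point of $S$. We find that $(S,B_S+G|_S)$ is lc and has a non-klt centre mapping to $z$. As the $g_j$ are general, this means that $c=\lct(S,B_S;\mm_z)$. By \eqref{e-disc} and \eqref{e-hurwitz}, this is the threshold on $W^\nu$.
\end{proof}

By (G1) and Proposition \ref{p-adj}, the numbers $\vol(H|_W)$, for strata $W$ on which $H$ is ample, lie in a DCC set $\Lambda\subset\Q^{>0}$ depending only on $d$ and $\Phi$. Points have volume $1$. Let $\delta=\min\Lambda$.

\subsection{Proofs of \ref{t-stratum} and \ref{t-slc}}

\begin{proof}[Proof of Theorem \ref{t-stratum}]
We first find a bounded $m$ such that $m(K_X+B)\sim0$ over a neighbourhood of each point of $W$. We use induction on $k=\dim W$. For $k=0$ this is Proposition \ref{p-local}.

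Let $k>0$. The pair $(W^\nu,B_W+M_W)$ belongs to $\mathcal F(k,\Psi,p,v)$. Each of its centres $W''$ is finite over a stratum $W'$, and
$$
\vol(H_W|_{W''})=\deg(W''/W')\cdot\vol(H|_{W'}),\qquad\vol(H|_{W'})\ge\delta .
$$
Together with Proposition \ref{p-adj}(3), this verifies condition (2) of Theorem \ref{t-criterion}. So a bounded multiple of $H_W$ is very ample, and the numbers $\vol(H_W|_{W''})$ lie in a fixed finite set. Hence $\deg(W''/W')$ is bounded, and $\vol(H|_{W'})$ also lies in a fixed finite set. By Proposition \ref{p-adj}(2) and induction, we have the required bound at all points of the strata properly contained in $W$.

Let $z$ be any other closed point of $W$. By Proposition \ref{p-adj}(4) and the last assertion of Theorem \ref{t-criterion}, $c=\lct(X,B;\mm_z)$ lies in a fixed finite set. Take $G$ as in \eqref{e-G}. Then $G$ has bounded Cartier index, and the coefficients of $B+f^*G$ lie in a fixed DCC set. Since $z$ is a stratum for $(X,B+f^*G)$, Proposition \ref{p-local} shows that a bounded multiple of $K_X+B+f^*G$ is trivial over a neighbourhood of $z$. The same then holds for $K_X+B$.

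Thus for a bounded $m\ge2$, the sheaf $L=f_*\OO_X(m(K_X+B))$ is invertible near $W$ and pulls back to $\OO_X(m(K_X+B))$. By (Q), after replacing $m$ with a bounded multiple, $L|_W$ is very ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-slc}]
The components $Z_j$ are strata. Their volumes lie in the DCC set $\Lambda$ and add up to $v$, so they lie in a fixed finite set. Applying Theorem \ref{t-stratum} to each $Z_j$, we get a bounded $m\ge2$ and an ample line bundle $L$ on $Z$ with $m(K_X+B)\sim f^*L$. By (Q), we may assume that $L$ is very ample. The scheme $Z$ is reduced, and the $L$-degrees of its components add up to at most $m^dv$. Hence the $Z$ form a bounded family. If $X$ is normal, then $L\sim_\Q m(K_Z+B_Z+M_Z)$, so the generalised pairs are bounded as well.
\end{proof}

\end{document}
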